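\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{mainteo}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{ex}[teo]{Example}
\newtheorem{oss}[teo]{Remark}
\newtheorem{question}[teo]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title[The image of absolute Galois on moduli]{The absolute Galois group is the full symmetry group of the set of connected components of the moduli space of surfaces of general type}
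\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bauer, Catanese and Grunewald proved that $\Gal(\bar\Q/\Q)$ acts faithfully on the set of connected components of the moduli space of surfaces of general type. We determine the image of this action. A permutation of the components comes from an element of $\Gal(\bar\Q/\Q)$ if and only if it respects two relations. These record which components occur together in two commutative diagrams of dominant rational maps, one with five vertices and one with six.
\end{abstract}

\maketitle

\section*{Introduction}

In 1964 Serre \cite{serre} found a smooth projective variety over a number field whose fundamental group depends on the complex embedding of the field. Galois conjugation can therefore move a variety out of its deformation class. For surfaces, every nontrivial field automorphism does so. Let $\M$ be Gieseker's moduli space of surfaces of general type \cite{gieseker}, and let
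$$\T:=\pi_0(\M)$$
be its set of connected components. Bauer, Catanese and Grunewald showed that $\Gal(\bar\Q/\Q)$ acts faithfully on $\T$ (see \cite{bcg07}, and \cite{bcg15} for the corrected proof). Easton and Vakil \cite{e-v} obtained the same result for irreducible components. Gonz\'alez-Diez and Jaikin-Zapirain \cite{g-j} then proved that the action on Beauville surfaces is already faithful, and that every element other than the identity and complex conjugation changes the fundamental group of one of them.

These theorems embed $\Gal(\bar\Q/\Q)$ in the group of permutations of the countable set $\T$. In this note we find the image.

The \emph{type} $t(S)\in\T$ of a complex surface $S$ of general type is the component containing its canonical model. Consider the following diagrams, in which the arrows are dominant rational maps.
$$
\begin{CD}
S_1 @>>> S_2 \\
@VVV @VVV \\
S_3 @>>> S_4 @<<< S_5
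\end{CD}
\qquad\qquad\qquad
\begin{CD}
S_2 @<<< S_1 @>>> S_4\\
@VVV @VVV @VVV\\
S_5 @<<< S_3 @>>> S_6
\end{CD}
$$
For $a_i\in\T$ we write $\R_5(a_1,\dots,a_5)$ if there is a commutative diagram of the first shape with $t(S_i)=a_i$ for all $i$. The second shape defines $\R_6(a_1,\dots,a_6)$ in the same way. A permutation $\varphi$ of $\T$ \emph{respects} a relation $\R$ if $\R(a_1,\dots,a_n)$ is equivalent to $\R(\varphi a_1,\dots,\varphi a_n)$.

\begin{mainteo}\label{main}
The action on $\T$ is an isomorphism of $\Gal(\bar\Q/\Q)$ onto the group of all permutations of $\T$ which respect $\R_5$ and $\R_6$.
\end{mainteo}

There is a variant in which no relation has more than four arguments. Let $\R_4$ be the relation defined by a single commutative square. A \emph{quotient} of $S$ is a dominant rational map to a surface of general type, taken up to birational equivalence of the target. We write $\E(a,b)$ if every surface of type $a$ has exactly one quotient of type $b$. A type is \emph{rigid} if the component has only one point.

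\begin{mainteo}\label{four}
A permutation of $\T$ comes from $\Gal(\bar\Q/\Q)$ if and only if it respects $\R_4$, $\E$ and the property of being rigid.
\end{mainteo}

Note how little is given in Theorem \ref{main}. The permutation acts only on components, not on individual surfaces or on maps, and it is not assumed to preserve any numerical invariant. The two relations involve only compact complex surfaces, their deformations and meromorphic maps. The theorem is thus a definition of $\Gal(\bar\Q/\Q)$ in which no number field occurs. The Krull topology is recovered as the topology of pointwise convergence on $\T$.

The problem of describing $\Gal(\bar\Q/\Q)$ as the full symmetry group of a geometric structure on which it acts faithfully goes back to Grothendieck \cite{groth}. The closest results known to us are Pop's solution of the question of Ihara and Oda--Matsumoto \cite{pop} and its refinements \cite{topaz, p-t}. There a symmetry is a compatible family of outer automorphisms of profinite fundamental groups. We use neither these results nor the faithfulness theorem, which we reprove along the way.

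The proof has three ingredients. First we dominate any surface over $\bar\Q$ by a rigid one, using Hirzebruch's ball quotient \cite{hirz} and Siu's rigidity theorem \cite{siu}. The idea of forcing equations by a configuration is von Staudt's. It was applied to surfaces by Paranjape \cite{paranjape}, Vakil \cite{vakil} and Easton--Vakil, and rigidity of Hirzebruch--Kummer coverings is studied in \cite{b-c}. Next we pass to \'etale coverings in which prescribed quotients can be recognized from types alone. This lifts a permutation of $\T$ to an automorphism of the group $\Aut(F/\bar\Q)$, where $F$ is an algebraic closure of $\bar\Q(x,y)$. Finally we show that this automorphism comes from an automorphism of $F$.

We have not been able to decide whether $\R_4$ alone suffices. The last section contains this question, and an example showing that bijectivity cannot be dropped from Theorem \ref{main}.

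\section{Types and function fields}\label{prelim}

We put $k:=\bar\Q\subset\C$. Surfaces are smooth, connected and projective, and a fibration is a morphism onto a curve with connected fibres. We use the following known facts on minimal surfaces of general type.

\begin{itemize}
\item[(F1)] If $S\dashrightarrow S'$ is dominant of degree $d$, then $c_1^2(S)\geq d\,c_1^2(S')$.
\item[(F2)] A surface has finitely many quotients (\cite{maehara}, \cite[Cor.~1.4]{h-m}) and finitely many automorphisms. Hence the quotients of a surface defined over $k$ are defined over $k$.
\item[(F3)] Minimal surfaces $X,X'$ of the same type are deformation equivalent (see \cite{guide}). So there is a diffeomorphism $\eta\colon X'\to X$ preserving the orientation and $c_1$. We call $(X',\eta)$ a \emph{deformation} of $X$.
\item[(F4)] For $g\geq2$, the existence of a fibration onto a curve of genus $g$ is a topological property \cite{cat91}, so it depends only on the type.
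\end{itemize}

An element $\sigma\in\Gal(k/\Q)$ extends to an automorphism of $\C$, and $t(S^\sigma)=\sigma\,t(S)$ for every complex surface $S$ of general type. Hence $\sigma$ respects all the relations defined in the introduction.

Fix an algebraic closure $F$ of $k(x,y)$ and put $G:=\Aut(F/k)$. A \emph{function field} is a subfield of $F$ which is finitely generated of transcendence degree two over $k$. Let $\cP$ be the set of function fields of surfaces of general type, ordered by inclusion. It is directed, its union is $F$, and it is closed under finite extensions. For $K\in\cP$ we denote by $t(K)$ and $c_1^2(K)$ the invariants of the minimal model, and we put
$$\cP_K:=\{A\in\cP\mid A\subset K\}.$$
This set is finite by (F2). By (F1),
\begin{equation}\label{equal}
A\in\cP_K\ \text{ and }\ c_1^2(A)\geq c_1^2(K)\quad\Longrightarrow\quad A=K .
\end{equation}
In particular, two nested fields of the same type are equal.

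Every type is the type of a field in $\cP$. The fields of a rigid type form a single $G$-orbit, while a nonrigid type contains infinitely many fields which are pairwise nonisomorphic over $k$. Every $\psi\in\Aut(F)$ preserves $k$, and $t(\psi K)=\psi|_k\, t(K)$.

A diagram of complex surfaces can be spread out over an irreducible $k$-variety and specialized at a general $k$-point. This does not change the types. Embedding the function fields in $F$, we obtain the following description of our relations, in which all fields belong to $\cP$.

\begin{itemize}
\item $\R_4(a;b_1,b_2;c)$: there are $M\supset U_1,U_2$ and $A\subset U_1\cap U_2$, of types $a,b_1,b_2,c$.
\item $\R_5(a;b_1,b_2;c;d)$: moreover $A$ is contained in a field of type $d$.
\item $\R_6(a;b_1,b_2,b_3;c_1,c_2)$: there are $M\supset U_1,U_2,U_3$ of types $a,b_1,b_2,b_3$, and $A_i\subset U_i\cap U_{i+1}$ of type $c_i$, for $i=1,2$.
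\end{itemize}
Clearly $\R_4(a;b_1,b_2;c)$ is equivalent to $\R_5(a;b_1,b_2;c;c)$. We write $a\succeq c$ for $\R_4(a;a,a;c)$, which means that some field of type $a$ contains one of type $c$.

\begin{lem}\label{kummer}
Let $K$ be a function field and $u,v\in K\setminus k$. If $K(\sqrt[\ell]{u-c})=K(\sqrt[\ell]{v-c})$ for all $c\in\Q$ and all primes $\ell$, then $u=v$.
\end{lem}

\begin{proof}
Work on a smooth projective model of $K$. Comparing the branch divisors for large $\ell$, we see that the divisors of $u-c$ and $v-c$ have the same support. For all but finitely many $c$, no component of the zero divisor of $u-c$ is a pole of $v$, so $v=c$ on each such component. Thus $u-v$ vanishes on infinitely many curves.
\end{proof}

\begin{cor}\label{faithful}
The group $\Aut(F)$ acts faithfully on $\cP$.
\end{cor}

\begin{proof}
Let $\psi$ act trivially, and let $u\in F\setminus k$. Choose $K\in\cP$ containing $u$. Since $\psi$ preserves $K$ and all the fields $K(\sqrt[\ell]{u-c})$, the lemma gives $\psi(u)=u$. Such elements $u$ generate $F$.
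\end{proof}

\section{Rigid surfaces obtained from Hirzebruch's ball quotient}\label{rigid}

Let $Q$ be the Fermat quintic curve $u^5+v^5=1$, of genus $6$, and let $\tau:=u^5\colon Q\to\PP^1$. Let $Y$ be the minimal surface with function field
$$k\big(\sqrt[5]{x},\sqrt[5]{y},\sqrt[5]{1-x},\sqrt[5]{1-y},\sqrt[5]{x-y}\big).$$
This is the Kummer covering of exponent $5$ of the complete quadrangle. By Hirzebruch \cite{hirz}, it is a compact quotient of the complex $2$-ball.

Let $X$ be a minimal surface of general type over $k$. We call a nonconstant function $f\in k(X)$ \emph{quintic} if $f$ and $1-f$ are fifth powers in $k(X)$. A choice of the two roots gives a morphism $a_f\colon X\to Q$ with $\tau\circ a_f=f$.

Let $(X',\eta)$ be a deformation of $X$. We say that $f$ \emph{persists} if $a_f\circ\eta$ is homotopic to a holomorphic map $a'_f\colon X'\to Q$. Such a map is nonconstant. It is also unique, because its homotopy class determines the pull-backs of the holomorphic $1$-forms, and the canonical map of $Q$ is an embedding. We put
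$$f':=\tau\circ a'_f\in\C(X').$$
This function does not depend on the choice of the roots. Both $f'$ and $1-f'$ are fifth powers in $\C(X')$. Exchanging $u$ and $v$, we see that $1-f$ persists too, with $(1-f)'=1-f'$.

A pair of functions is \emph{independent} if it is algebraically independent over $k$.

\begin{lem}\label{siu}
Let $(f,g)$ be an independent pair in $k(X)$.
\begin{enumerate}
\item If $f$, $g$ and $fg$ are quintic, then they persist, $(fg)'=f'g'$, and $f',g'$ are algebraically independent over $\C$.
\item If the six functions
\begin{equation}\label{six}
f,\quad g,\quad fg,\quad f+g,\quad \frac{f}{f+g},\quad\frac{g}{f+g}
\end{equation}
are quintic, then they all persist, and moreover $(f+g)'=f'+g'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $x=fg$ and $y=g$. Then $x-y=g(f-1)$ is a fifth power, so we obtain a dominant rational map $p\colon X\to Y$. It is a morphism, since $Y$ contains no rational curve. By Eells and Sampson \cite{e-s}, $p\circ\eta$ is homotopic to a harmonic map $p'$. This map has nonzero degree, hence real rank $4$ at some point. By Siu's theorem \cite{siu}, a harmonic map from a compact K\"ahler manifold to a compact ball quotient which has rank at least $4$ somewhere is holomorphic or antiholomorphic. Now
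$$p'^*c_1(Y)\cdot c_1(X')=p^*c_1(Y)\cdot c_1(X)>0,$$
whereas an antiholomorphic map would make the left hand side nonpositive. So $p'$ is holomorphic and surjective.

The functions $x$, $y$ and $x/y$ are quintic on $Y$. Composing the three corresponding maps $Y\to Q$ with $p'$, we find that $fg$, $g$ and $f$ persist, with $(fg)'=x\circ p'$, $g'=y\circ p'$ and $f'=(x/y)\circ p'$.

(2) Put $h=f/(f+g)$. Applying (1) to the pairs $(h,f+g)$ and $(1-h,f+g)$ gives $f'=h'(f+g)'$ and $g'=(1-h')(f+g)'$. Add the two equations.
\end{proof}

\begin{prop}\label{pin}
Let $K$ be a function field and $f_1,\dots,f_r\in K\setminus k$. There is a field $L\in\cP$ containing $K$, in which the $f_j$ are quintic, with the following property.

Let $X$ be a minimal surface over $k$ with $L\subset k(X)$, and let $(X',\eta)$ be a deformation of $X$. Then the $f_j$ persist, and there is an embedding of fields $\rho\colon L\to\C(X')$ such that $\rho(f_j)=f_j'$ and $\rho(L)$ is linearly disjoint from $\C$ over $\rho(k)=k$.
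\end{prop}

\begin{proof}
Choose an independent pair $(z,w)$ in $K$. Let $R\subset K$ be a finitely generated ring containing $z$, $w$, the $f_j$, and generators of $K$ over $k$. Since $R$ is finitely presented over $\Z$, there is a finite generating set $A\subset R\setminus\{0\}$, containing $1,z,w$ and the $f_j$, such that $R$ is defined by the relations $a+b=c$ and $ab=c$ which hold in $A\cup\{0\}$. Indeed, it suffices to adjoin to a set of generators the elements $\pm1$ and all the nonzero intermediate values which occur in evaluating the defining relations.

Pairs of positive integers are Zariski dense in the plane. So a smooth model of $K$ has a point $q$ at which all elements of $A$ are regular and nonzero, $dz\wedge dw\neq0$, and $m:=z(q)$ and $n:=w(q)$ are positive integers. Then $Z:=z-m$ and $W:=w-n$ are local coordinates at $q$. Consider the following finite list of pairs:
\begin{itemize}
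\item[(i)] $(aZ,bW)$ and $(bZ,aZ+W)$, for $a,b\in A$;
\item[(ii)] $(z-j,w)$ and $((z-j)w,w)$ for $0\leq j\leq m$, together with $(w-j,z)$ and $((w-j)z,z)$ for $0\leq j\leq n$;
\item[(iii)] for each nonconstant $a\in A$, one of the pairs $(a,Z)$, $(a,W)$ which is independent.
\end{itemize}
All these pairs are independent. For (i) this holds because their Jacobians do not vanish at $q$. Let $L$ be obtained from $K$ by adjoining the fifth roots of $h$ and $1-h$, for all the functions $h$ attached by \eqref{six} to these pairs. Then $L$ contains a copy of $k(Y)$, so $L\in\cP$.

Let $X$ and $(X',\eta)$ be as in the statement. By Lemma \ref{siu}, the operation $h\mapsto h'$ respects the sum and the product of each pair in the list. Put $\rho(0):=0$, and $\rho(a):=(aZ)'/Z'$ for $a\in A$. From $(aZ)'W'=(aZW)'=Z'(aW)'$ we get $(aW)'=\rho(a)W'$. If $ab=c$ in $A$, then
$$\rho(a)Z'\cdot\rho(b)W'=(cZW)'=\rho(c)Z'W'.$$
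If $a,b\in A$ and $a+b=c\in A\cup\{0\}$, then
$$\rho(c)Z'+W'=(cZ+W)'=(bZ)'+(aZ+W)'=\rho(b)Z'+\rho(a)Z'+W'.$$
Hence $\rho$ extends to a ring homomorphism $R\to\C(X')$.

By (iii), $\rho(a)=a'$ for every nonconstant $a\in A$. In particular $\rho(z)=z'$ and $\rho(w)=w'$, and these are algebraically independent over $\C$. As $R$ is a domain algebraic over $\Z[z,w]$, the map $\rho$ is injective. It therefore extends to the fraction field $K_0$ of $R$.

By (ii) we have $(z-j)'w'+w'=(z-j+1)'w'$ for $1\leq j\leq m$, whence $Z'=z'-m=\rho(Z)$. Likewise $W'=\rho(W)$. It follows that $\rho(h)=h'$ for both members of each pair in the list, and then for all the functions \eqref{six} attached to it.

Now $L$ is the splitting field over $K_0$ of the polynomials with rational coefficients and of the polynomials $T^5-h$ and $T^5-(1-h)$. Their images under $\rho$ split in $\C(X')$, so $\rho$ extends to $L$. The field $\rho(L)$ is algebraic over $k(z',w')$, hence algebraically disjoint from $\C$ over $k$. Since $k$ is algebraically closed, the two fields are linearly disjoint.
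\end{proof}

We shall use the following observation. Let $V\to Q$ be a nonconstant morphism from a smooth connected projective variety, and let $e$ be the degree of the finite part of its Stein factorization. The image of $\pi_1(V)$ in $\pi_1(Q)$ has index at most $e$. So a connected cyclic \'etale covering of $Q$ of prime degree $p>e$ remains connected over $V$. Moreover, a fibre product of connected coverings of pairwise coprime degrees is connected.

\begin{cor}\label{rigidcover}
The minimal model $X_0$ of $L$ is rigid. More generally, let $Q_j\to Q$, $1\leq j\leq r$, be connected cyclic \'etale coverings whose degrees $p_j$ are distinct and sufficiently large primes. Then the fibre product $X$ over $X_0$ of their pull-backs under the maps $a_{f_j}$ is connected and rigid.
\end{cor}

\begin{proof}
We treat $X$; for $X_0$ one omits the coverings. Let $(X',\eta)$ be a deformation of $X$, let $\rho$ be as in Proposition \ref{pin}, and put $\sigma:=\rho|_k$. Then $\rho$ gives a dominant rational map $X'\dashrightarrow X_0^\sigma$. The fifth roots of $f_j'$ and $1-f_j'$ lie in $\rho(L)$. So $a'_{f_j}$ factors through a map $X_0^\sigma\to Q$, which differs from $a_{f_j}^\sigma$ by an automorphism of $Q$. Moreover $a'_{f_j}$ lifts to $Q_j$, since it is homotopic to a map which does.

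Therefore $X'$ dominates the fibre product $X_1$ over $X_0^\sigma$ of the pull-backs of the $Q_j$. By the observation above, $X_1$ is a connected \'etale covering of $X_0^\sigma$ of degree $\prod p_j$. It is minimal, it is defined over $k$, and $c_1^2(X_1)=c_1^2(X)=c_1^2(X')$. By (F1), $X'\cong X_1$.

Thus the component $t(X)$ has countably many complex points. Being connected and of finite type, it has only one.
\end{proof}

\section{Subfields which are determined by their type}\label{solitary}

\begin{df}
Let $M\in\cP$. A field $U\in\cP_M$ is \emph{solitary} in $M$ if no other element of $\cP_M$ has type $t(U)$.
\end{df}

We want to write prescribed fields as intersections of solitary subfields of a rigid field. We begin by choosing suitable generators.

\begin{lem}\label{generators}
Let $K_1,\dots,K_s\subset K$ be function fields, not necessarily distinct. There are pairwise independent functions $f_\alpha\in K$, indexed by a disjoint union $I=I_1\sqcup\dots\sqcup I_s$ of sets with three elements, such that $K_i=k(f_\alpha\mid\alpha\in I_i)$ and
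\begin{equation}\label{disjoint}
\Big[K\cdot\prod_{\alpha\in I}E_\alpha:K\Big]=\prod_{\alpha\in I}[E_\alpha:k(f_\alpha)]
\end{equation}
for all finite extensions $E_\alpha\subset F$ of the fields $k(f_\alpha)$.
\end{lem}

\begin{proof}
Let $S$ and $S_i$ be smooth projective models of $K$ and $K_i$. Choose points $q_\alpha\in S$, $\alpha\in I$, at which each map $S\dashrightarrow S_i$ is defined and \'etale, and which have distinct images in each $S_i$. Let $x_\alpha,y_\alpha$ be local coordinates at $q_\alpha$, and let $\mathcal O_i\subset K_i$ be the semilocal ring of $S_i$ at the images of all these points. By the Chinese remainder theorem, for $\alpha\in I_i$ there are $u_\alpha,v_\alpha\in\mathcal O_i$ such that, modulo the squares of the maximal ideals,
$$(u_\alpha,v_\alpha)\equiv(x_\alpha,y_\alpha)\ \text{ at }q_\alpha,\qquad (u_\alpha,v_\alpha)\equiv(y_\beta,1)\ \text{ at }q_\beta\quad(\beta\neq\alpha).$$
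Put $f_\alpha:=u_\alpha/v_\alpha$.

For $c\in k$, the equation $u_\alpha=cv_\alpha$ defines near $q_\alpha$ a smooth curve $D_{\alpha,c}$, on which $y_\alpha$ is a local parameter. Hence $f_\alpha-c$ vanishes to order one along $D_{\alpha,c}$, while $f_\beta$ is nonconstant on this curve for every $\beta\neq\alpha$. In particular the $f_\alpha$ are pairwise independent. Also $k(f_\alpha)$ is algebraically closed in $K$, because it maps isomorphically onto the function field of the exceptional curve over $q_\alpha$.

Let $\Omega$ be the compositum of $K$ with the algebraic closures of the fields $k(f_\beta)$, $\beta\neq\alpha$. It is Galois over $K$. It is unramified along $D_{\alpha,c}$, since the valuation of this curve is trivial on each of these $k(f_\beta)$. So the algebraic closure of $k(f_\alpha)$ in $\Omega$ is a Galois extension of $k(f_\alpha)$ which is unramified at every $c\in k$. As the affine line is simply connected, this extension is trivial. Thus $\Omega$ and $E_\alpha$ are linearly disjoint over $k(f_\alpha)$, and \eqref{disjoint} follows by induction.

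It remains to arrange that the three functions indexed by $I_i$ generate $K_i$. Two of them generate a subfield over which $K_i$ is finite, so there are finitely many intermediate fields. For the third index $\alpha$, we may add to $u_\alpha$ any element of a certain nonzero ideal $\mathfrak a\subset\mathcal O_i$ without affecting the congruences. The affine $k$-space $(u_\alpha+\mathfrak a)/v_\alpha$ generates the field $K_i$. It is therefore not contained in any proper intermediate field, nor in their finite union.
\end{proof}

Given fields $U_1,\dots,U_s$ and a nonempty set $J\subset\{1,\dots,s\}$, we write $U_J$ for the compositum of the $U_i$ with $i\in J$.

\begin{prop}\label{mark}
Let $K_1,\dots,K_s\subset K$ be function fields, not necessarily distinct. There are a rigid field $M\in\cP$ containing $K$, and fields $U_i\in\cP_M$ containing $K_i$, such that
\begin{enumerate}
\item every $U_J$ is solitary in $M$;
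\item $U_J\cap U_{J'}=K_J\cap K_{J'}$ whenever $J$ and $J'$ are disjoint.
\end{enumerate}
\end{prop}

\begin{proof}
Take the $f_\alpha$ from Lemma \ref{generators} and apply Proposition \ref{pin} to them. Let $X_0$ be the minimal model of $L$, and let $X_0\to B_\alpha\to Q$ be the Stein factorization of $a_{f_\alpha}$. Denote by $b_\alpha\geq6$ the genus of $B_\alpha$, and fix a general fibre $\Phi_\alpha$ of $X_0\to B_\alpha$.

Let $N$ be an integer which is large with respect to these data. By the prime number theorem there are distinct primes $p_\alpha$ with
$$N<p_\alpha(b_\alpha-1)<2N.$$
Choose connected cyclic \'etale coverings $Q_\alpha\to Q$ of degree $p_\alpha$, with groups $\Gamma_\alpha$. Let $X\to X_0$ be the rigid covering of Corollary \ref{rigidcover}, with group $\Gamma=\prod\Gamma_\alpha$, and put $M:=k(X)\subset F$.

The curve $C_\alpha:=B_\alpha\times_QQ_\alpha$ is connected, of genus $c_\alpha=p_\alpha(b_\alpha-1)+1$. The $c_\alpha$ are distinct, because the primes $p_\alpha$ are distinct and larger than all the $b_\beta$. Over $\Phi_\alpha$, a fibre $\tilde\Phi_\alpha$ of the map $\pi_\alpha\colon X\to C_\alpha$ is an \'etale covering with group $\Gamma^\alpha:=\prod_{\beta\neq\alpha}\Gamma_\beta$. It is connected, since $a_{f_\beta}$ is nonconstant on $\Phi_\alpha$ for $\beta\neq\alpha$ and $p_\beta$ is large. So $\pi_\alpha$ is a fibration.

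\smallskip\noindent
{\em Step 1. We have $H^0(\Omega^1_X)=H^0(\Omega^1_{X_0})\oplus\bigoplus_\alpha P_\alpha$, where $P_\alpha$ is the sum of the nontrivial $\Gamma_\alpha$-eigenspaces in $\pi_\alpha^*H^0(\Omega^1_{C_\alpha})$.}

The rational representation $V:=H^1(X,\Q)/\pi_\alpha^*H^1(C_\alpha,\Q)$ of $\Gamma$ embeds $\Gamma^\alpha$-equivariantly in $H^1(\tilde\Phi_\alpha,\Q)$. Let $\lambda$ be a character of $\Gamma^\alpha$. The $\lambda$-eigenspace of $H^1(\tilde\Phi_\alpha,\C)$ is the first cohomology of a local system of rank one on $\Phi_\alpha$. Its dimension is thus at most $2g(\Phi_\alpha)<p_\alpha-1$.

Suppose that $\chi\lambda$ occurs in $V\otimes\C$ for a nontrivial character $\chi$ of $\Gamma_\alpha$. Since $V$ is rational and $p_\alpha$ does not divide $|\Gamma^\alpha|$, all the $p_\alpha-1$ characters $\chi^j\lambda$, $0<j<p_\alpha$, occur. This is impossible. Hence $\Gamma_\alpha$ acts trivially on $V$, and every $\Gamma$-eigenform which is not fixed by $\Gamma_\alpha$ comes from $C_\alpha$.

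\smallskip\noindent
{\em Step 2. Every fibration $X\to C$ with $g(C)>N$ is one of the $\pi_\alpha$.}

We may assume $N>h^0(\Omega^1_{X_0})$. Then there are linearly independent forms $\omega,\xi\in\bigoplus P_\alpha$ which are pulled back from $C$. Denote their components by $\omega_\alpha,\xi_\alpha$. For $\alpha\neq\beta$, consider the part of the equation $\omega\wedge\xi=0$ belonging to the characters which are nontrivial exactly on $\Gamma_\alpha$ and $\Gamma_\beta$. It reads $\omega_\alpha\wedge\xi_\beta=\xi_\alpha\wedge\omega_\beta$. As $X$ dominates $C_\alpha\times C_\beta$, this means that
$$\omega_\alpha\otimes\xi_\beta=\xi_\alpha\otimes\omega_\beta .$$
If two components $\omega_\alpha,\omega_\beta$ were nonzero, we would get $\xi_\alpha=c\,\omega_\alpha$ for some $c\in\C$. The same equations, with $\alpha$ fixed and $\beta$ varying, would then give $\xi=c\,\omega$. So $\omega$ lies in a single $P_\alpha$. The fibres of both $X\to C$ and $\pi_\alpha$ are integral curves of $\omega$, and the two fibrations coincide.

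\smallskip\noindent
{\em Step 3. Proof of (1).}

Put $E_\alpha:=k(C_\alpha)\subset M$, a finite extension of $k(f_\alpha)$. Let $U_i$ be the compositum of the $E_\alpha$ with $\alpha\in I_i$. It contains $K_i$. It is of general type, since it contains the function field of a product of two curves of genus at least $2$.

Let $U\in\cP_M$ have the same type as $U_J$, and let $\alpha\in I_J:=\bigcup_{i\in J}I_i$. The minimal model of $U_J$ has a fibration onto $C_\alpha$. By (F4), the minimal model of $U$ has a fibration onto a curve $C'$ of genus $c_\alpha$. By Step 2, the Stein factorization of $X\to C'$ passes through some $C_\beta$. If $d$ is the degree of $C_\beta\to C'$, Hurwitz's formula gives
$$dN<d(c_\alpha-1)\leq c_\beta-1<2N .$$
So $d=1$ and $c_\beta=c_\alpha$, that is, $\beta=\alpha$. This shows that $E_\alpha\subset U$, an inclusion which can be checked over $\C$. Hence $U_J\subset U$, and $U=U_J$ by \eqref{equal}.

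\smallskip\noindent
{\em Step 4. Proof of (2).}

Put $e_J:=\prod_{\alpha\in I_J}[E_\alpha:k(f_\alpha)]$. By \eqref{disjoint} we have $[KU_J:K]=e_J\geq[U_J:K_J]$. So $U_J$ and $K$ are linearly disjoint over $K_J$, and $U_J\cap K=K_J$. If $J$ and $J'$ are disjoint, \eqref{disjoint} also gives $KU_J\cap KU_{J'}=K$. Therefore $U_J\cap U_{J'}=U_J\cap U_{J'}\cap K=K_J\cap K_{J'}$.
\end{proof}

For $K\in\cP$, apply Proposition \ref{mark} to the list in which every $A\in\cP_K$ occurs twice. We obtain a rigid field $M$ and, for each $A$, two solitary subfields $U_A,V_A$ with $U_A\cap V_A=A$. We call these data a \emph{marking} of $K$.

\begin{prop}\label{inner}
Every order preserving map $h\colon\cP\to\cP$ with $t\circ h=t$ is induced by a unique element of $G$.
\end{prop}

\begin{proof}
Choose a marking of $K\in\cP$. Since $M$ is rigid, there is $g\in G$ with $gM=h(M)$. Since $U_A$ and $V_A$ are solitary, $h(U_A)=gU_A$ and $h(V_A)=gV_A$. Hence $h(A)\subset gU_A\cap gV_A=gA$, and $h(A)=gA$ by \eqref{equal}.

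So the set of $k$-isomorphisms $K\to h(K)$ which induce $h$ on $\cP_K$ is nonempty. It is finite by (F2). As $K$ varies, these sets form an inverse system, whose limit is therefore nonempty. An element of the limit is a $k$-embedding $F\to F$ inducing $h$. It is onto, because its image is algebraically closed of transcendence degree two. Uniqueness is Corollary \ref{faithful}.
\end{proof}

\section{Recovering the field from its automorphism group}\label{field}

For a function field $K$, put $G_K:=\Gal(F/K)$ and $N_K:=\{g\in G\mid gK=K\}$. We give $G$ the topology in which the $G_K$ are a basis of neighbourhoods of the identity. By Galois theory, the $G_K$ are exactly the compact open subgroups of $G$. The normalizer of $G_K$ is $N_K$, and $N_K/G_K=\Aut(K/k)$.

\begin{teo}\label{autG}
For every automorphism $\theta$ of the topological group $G$ there is $\psi\in\Aut(F)$ such that $\theta(g)=\psi g\psi^{-1}$ for all $g\in G$.
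\end{teo}

We claim no novelty for this statement. The analogous problem in transcendence degree one was treated by Rovinsky \cite{rovinsky}, and in our case it is a weak form of the conjecture of Bogomolov and Pop, for which see \cite{silberstein}. We give a direct proof, in the spirit of D\'eserti's work on the Cremona group \cite{deserti}. It rests on the theorem of Schreier and van der Waerden (\cite{s-w}, \cite[Ch.~IV]{dieudonne}): for infinite fields $E$ and $E'$, every isomorphism $\PSL_2(E)\to\PSL_2(E')$ is induced by a field isomorphism, followed by conjugation with an element of $\PGL_2(E')$.

\begin{proof}
For a function field $K$, define $K^*$ by $\theta(G_K)=G_{K^*}$. The map $K\mapsto K^*$ preserves inclusions and composita, and $\theta$ induces an isomorphism $\Aut(K/k)\to\Aut(K^*/k)$.

By a \emph{curve field} we mean a subfield $E\subset F$ which is the function field of a $k$-curve of positive genus. A \emph{ruled field} is a field $L=E(y)$, where $E$ is a curve field and $y\in F$ is transcendental over $E$. By L\"uroth's theorem $L$ determines $E$. So $\Sigma_L:=\PSL_2(E)$ is a normal subgroup of $\Aut(L/k)$ with virtually solvable quotient. It is infinite and simple, and it contains every infinite simple subgroup of $\Aut(L/k)$.

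\smallskip\noindent
{\em Step 1. If $L$ is ruled, so is $L^*$.}

If $L^*$ were rational, the simple group $\PGL_3(k)$ would embed in $\Sigma_L$. This is impossible, since $\PGL_2(E)$ does not contain $(\Z/3)^2$.

Suppose that $L^*$ has nonnegative Kodaira dimension, with minimal model $S$. Then $\Sigma_L$ embeds in $\Aut(S)$. It acts trivially on the N\'eron--Severi group modulo torsion, because $\mathrm{GL}_n(\Z)$ is residually finite. The automorphisms with this property form an algebraic group. Its identity component is an abelian variety, since $S$ is not birationally ruled. Thus $\Sigma_L$ would be virtually abelian, which is absurd. The classification of surfaces leaves only the ruled case.

\smallskip\noindent
{\em Step 2. There are field isomorphisms $\psi_L\colon L\to L^*$, for all ruled fields $L$, such that}
\begin{equation}\label{equiv}
\theta(g)\circ\psi_L=\psi_{gL}\circ g\quad\text{on }L,\qquad\text{for all }g\in G.
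\end{equation}

The isomorphism induced by $\theta$ maps $\Sigma_L$ onto $\Sigma_{L^*}$. By the theorem of Schreier and van der Waerden, it is given on $\Sigma_L$ by conjugation with a field isomorphism $\psi_L\colon L\to L^*$.

This property determines $\psi_L$. Indeed, let $\beta$ be an automorphism of the field $L=E(y)$ which commutes with $\Sigma_L$. Commuting with $y\mapsto y+1$ gives $\beta(y)=y+a$ with $a\in E$. Commuting with $y\mapsto y+e$ then gives $\beta(e)=e$ for all $e\in E$, and commuting with $y\mapsto4y$ gives $a=0$. Since $\theta(g)\circ\psi_L\circ g^{-1}$ has the defining property of $\psi_{gL}$, we obtain \eqref{equiv}.

\smallskip\noindent
{\em Step 3. For $L=E(y)$ and every prime $\ell$ we have $L(\sqrt[\ell]{y})^*=L^*\big(\sqrt[\ell]{\psi_L(y)}\big)$.}

Let $s^\ell=y$. The field $L_1:=E(s)$ is ruled, and it is Galois over $L$. By \eqref{equiv}, the fixed field of $\theta(G_L)$ in $L_1^*$ is $\psi_{L_1}(L)$, so $\psi_{L_1}(L)=L^*$. Again by \eqref{equiv}, the automorphism $\beta:=\psi_L^{-1}\circ\psi_{L_1}|_L$ of $L$ commutes with all elements of $N_L\cap N_{L_1}$. In particular it commutes with the $E$-automorphisms $y\mapsto2^\ell y$ and $y\mapsto1/y$. The first gives $\beta(y)=ay$ with $a\in E$, and the second gives $a^2=1$. So $L_1^*$ is generated over $L^*$ by $\psi_{L_1}(s)$, which is an $\ell$-th root of $\pm\psi_L(y)$.

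\smallskip\noindent
{\em Step 4. The $\psi_L$ are the restrictions of one automorphism $\psi$ of $F$.}

Let $y\in F\setminus k$ be transcendental over two curve fields $E_1,E_2$. Put $u_i:=\psi_{E_i(y)}(y)$ and $K:=E_1E_2(y)$. For $c\in\Q$, Step 3 applied to the generator $y-c$ of $E_i(y)$ gives
$$K^*(\sqrt[\ell]{u_1-c})=K(\sqrt[\ell]{y-c})^*=K^*(\sqrt[\ell]{u_2-c}).$$
By Lemma \ref{kummer}, $u_1=u_2$. We can thus define $\psi(y):=\psi_{E(y)}(y)$, for any curve field $E$ over which $y$ is transcendental.

Let $L=E(y)$ and $x\in E\setminus k$. Choose a curve field $E_1$ containing $y$, and put $L_1:=E_1(x)$. For $n=1,2$, the element $x+ny$ generates $L$ over $E$ and $L_1$ over $E_1$. Hence
$$\psi_L(x)+n\,\psi(y)=\psi(x+ny)=\psi(x)+n\,\psi_{L_1}(y),$$
and these two equations give $\psi_L(x)=\psi(x)$. For $c\in k$ it follows that
$$\psi(x+c)-\psi(x)=\psi_L(c)=\psi(y+c)-\psi(y).$$
Any two elements of $F\setminus k$ are independent from a common third one. So this value depends only on $c$, and we call it $\psi(c)$.

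Now $\psi$ is defined on $F$. For every ruled field $L=E(y)$, it agrees with $\psi_L$ on $E$ and on all generators of $L$ over $E$. Two elements $a,b\in F$ either lie in one curve field, or are independent. In the second case we can choose $E\ni a$, and then each of $b$, $a+b$ and $ab$ generates $E(b)$ over $E$. In both cases $\psi$ respects $a+b$ and $ab$. So $\psi$ is a field homomorphism extending all the $\psi_L$. It is onto, since its image is algebraically closed of transcendence degree two over $\Q$.

Every element of $F$ lies in a ruled field, so \eqref{equiv} gives $\theta(g)\psi=\psi g$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

Let $\varphi$ be a permutation of $\T$ which respects $\R_5$ and $\R_6$. It then respects $\R_4$ and $\succeq$. Everything we prove about $\varphi$ also holds for $\varphi^{-1}$.

We shall repeatedly use the following remark. Let $M$ be rigid, and let $U_1,U_2$ be solitary in $M$. Then
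\begin{equation}\label{read}
\R_4\big(t(M);t(U_1),t(U_2);c\big)\iff U_1\cap U_2\text{ contains a field of type }c .
\end{equation}
Indeed, in any square with these types we can move the top field to $M$ by an element of $G$, and the two middle fields then become $U_1$ and $U_2$.

\begin{lem}\label{rigidtransfer}
If the type $m$ is rigid, so is $\varphi m$.
\end{lem}

\begin{proof}
Suppose that $\varphi m$ is not rigid. By Corollary \ref{rigidcover} there is a rigid field $P$ containing a field of type $\varphi m$. Since $\cP_P$ is finite, there is a field $K$ of type $\varphi m$ which has no $k$-embedding in $P$. By Proposition \ref{mark} we have $K=U_1\cap U_2$, with $U_1,U_2$ solitary in a rigid field $M$. Let $a,b_1,b_2,d$ be the types which $\varphi$ maps to $t(M),t(U_1),t(U_2),t(P)$.

Then $\R_4(a;b_1,b_2;m)$ and $d\succeq m$ hold. All fields of type $m$ are isomorphic, so the square and the arrow can be glued, and $\R_5(a;b_1,b_2;m;d)$ holds. Applying $\varphi$, we obtain
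$$\R_5\big(t(M);t(U_1),t(U_2);\varphi m;t(P)\big).$$
In a diagram with these types we may assume that the top and middle fields are $M,U_1,U_2$. The bottom field is then a subfield of $K$ of the same type as $K$, so it is $K$. Thus $K$ lies in a field of type $t(P)$. This field is isomorphic to $P$, a contradiction.
\end{proof}

\begin{lem}\label{solitarytransfer}
Let $U$ be solitary in a rigid field $M$, and let $M'$ have type $\varphi\, t(M)$. Then $M'$ contains exactly one field of type $\varphi\, t(U)$.
\end{lem}

\begin{proof}
Put $u:=t(U)$. Since $t(M')\succeq\varphi u$ and $M'$ is rigid, there is at least one such field. Let $A_1,A_2\subset M'$ both have type $\varphi u$. By Proposition \ref{mark} there are a rigid field $W\supset M'$ and solitary subfields $V_i\supset A_i$ of $W$ with $V_1\cap V_2=A_1\cap A_2$. Let $a,b_1,b_2$ be the types which $\varphi$ maps to $t(W),t(V_1),t(V_2)$.

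The fields $W$; $V_1,M',V_2$; $A_1,A_2$ form a double square. So $\R_6(a;b_1,t(M),b_2;u,u)$ holds. In a diagram with these types, the two bottom fields are subfields of type $u$ of a field isomorphic to $M$. Hence they are equal, and $\R_4(a;b_1,b_2;u)$ holds. Applying $\varphi$ and \eqref{read}, we find a field of type $\varphi u$ inside $V_1\cap V_2=A_1\cap A_2$. By \eqref{equal} it equals both $A_1$ and $A_2$.
\end{proof}

From now on we use only these two lemmas and the relation $\R_4$.

\begin{lem}\label{local}
For every $K\in\cP$ there is an order preserving map $h\colon\cP_K\to\cP$ with $t\circ h=\varphi\circ t$.
\end{lem}

\begin{proof}
Choose a marking of $K$, with rigid field $M$, and choose a field $M'$ of type $\varphi\,t(M)$. The field $M'$ is rigid by Lemma \ref{rigidtransfer}. Let $U$ be one of the composita $U_J$ of Proposition \ref{mark}. We denote by $U'$ the unique subfield of $M'$ of type $\varphi\,t(U)$, given by Lemma \ref{solitarytransfer}. For two such composita $U$ and $V$ we claim:
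\begin{itemize}
\item[(a)] if $U\subset V$, then $U'\subset V'$;
\item[(b)] if $D:=U\cap V$ belongs to $\cP$, then $D':=U'\cap V'$ belongs to $\cP$ and has type $\varphi\,t(D)$.
\end{itemize}

For (a), apply $\varphi$ to $\R_4(t(M);t(V),t(V);t(U))$. By \eqref{read}, $V'$ contains a field of type $\varphi\,t(U)$, and this field must be $U'$.

For (b), we see in the same way that $D'$ contains a field $D_0$ of type $\varphi\,t(D)$. In particular $D'\in\cP$. Applying $\varphi^{-1}$ to the square $M';U',V';D'$, we see that $D$ contains a field of type $\varphi^{-1}t(D')$. So $t(D)\succeq\varphi^{-1}t(D')$, and therefore $t(D_0)\succeq t(D')$. By (F1), $c_1^2(D_0)\geq c_1^2(D')$, and \eqref{equal} gives $D_0=D'$.

Define $h(A):=U_A'\cap V_A'$. By (b) it has type $\varphi\,t(A)$. Let $A\subsetneq B$ in $\cP_K$. By Proposition \ref{mark}(2),
$$U_A\cap V_A=(U_AU_B)\cap V_A=U_B\cap V_A=A .$$
By (b), the three fields
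$$U_A'\cap V_A',\qquad (U_AU_B)'\cap V_A',\qquad U_B'\cap V_A'$$
have the same type. By (a), the second contains the other two. So all three are equal, and $h(A)\subset U_B'$. The same argument gives $h(A)\subset V_B'$. Hence $h(A)\subset h(B)$.
\end{proof}

\begin{prop}\label{global}
There is an automorphism $H$ of the ordered set $\cP$ with $t\circ H=\varphi\circ t$.
\end{prop}

\begin{proof}
Since $F$ is countable, Corollary \ref{rigidcover} gives a chain $K_1\subset K_2\subset\cdots$ of rigid fields with union $F$. Let $\mathcal H_n$ be the set of maps $\cP_{K_n}\to\cP$ as in Lemma \ref{local}. It is nonempty, and $G$ acts on it by composition. There are finitely many orbits. Indeed $h(K_n)$ has the rigid type $\varphi\,t(K_n)$, so it is unique up to $G$, and it has finitely many subfields in $\cP$.

The finite nonempty sets $G\backslash\mathcal H_n$ thus have a nonempty inverse limit. Take an element of the limit and choose representatives inductively, each extending the previous one. We obtain an order preserving map $H\colon\cP\to\cP$ with $t\circ H=\varphi\circ t$.

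Let $H^-$ be such a map for $\varphi^{-1}$. By Proposition \ref{inner}, both $H^-H$ and $HH^-$ are induced by elements of $G$. So $H$ is bijective, and its inverse $(H^-H)^{-1}H^-$ preserves the order.
\end{proof}

\noindent{\em Proof of Theorem \ref{main}.}
We saw in Section \ref{prelim} that Galois automorphisms respect $\R_5$ and $\R_6$.

Suppose that $\sigma\in\Gal(k/\Q)$ acts trivially on $\T$, and extend it to $\psi\in\Aut(F)$. By Proposition \ref{inner}, $\psi$ acts on $\cP$ like some $g\in G$. By Corollary \ref{faithful}, $\psi=g$, so $\sigma$ is the identity. This proves injectivity.

Now let $\varphi$ be as above, and let $H$ be given by Proposition \ref{global}. For $g\in G$, the map $HgH^{-1}$ preserves the order and the types. By Proposition \ref{inner} it is induced by a unique element $\theta(g)\in G$. The map $\theta$ is an automorphism of the abstract group $G$, and $\theta(N_K)=N_{H(K)}$ for all $K\in\cP$. We claim that
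\begin{equation}\label{stab}
\theta(G_K)=G_{H(K)}\qquad\text{for all }K\in\cP .
\end{equation}

The finite group $\Aut(K/k)$ acts on the minimal model of $K$. Choose irreducible curves $D_1,D_2$ on it which have trivial stabilizers and lie in different orbits. Let $a_i\in K$ have order $1$ along $D_i$, and order $0$ along all the other curves of the two orbits. The fields $K_i:=K(\sqrt{a_i})$ are distinct. No nontrivial element of $\Aut(K/k)$ fixes $a_i$ modulo squares, so $G_K=N_K\cap N_{K_i}$. Therefore
$$\theta(G_K)=N_{H(K)}\cap N_{H(K_i)}\supset G_{H(K_i)}\qquad(i=1,2).$$
Since $K_1\cap K_2=K$ and $H$ is an automorphism of $\cP$, we have $H(K_1)\cap H(K_2)=H(K)$. So the two open subgroups $G_{H(K_i)}$ generate $G_{H(K)}$, and $\theta(G_K)\supset G_{H(K)}$. The same argument for $H^{-1}$ gives the opposite inclusion, and \eqref{stab} follows.

By \eqref{stab}, $\theta$ is a homeomorphism. By Theorem \ref{autG}, it is conjugation by some $\psi\in\Aut(F)$. Then $G_{H(K)}=\psi G_K\psi^{-1}=G_{\psi K}$, that is, $H(K)=\psi K$. With $\sigma:=\psi|_k$ we conclude that
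$$\varphi\,t(K)=t(H(K))=t(\psi K)=\sigma\,t(K)$$
for all $K\in\cP$. Hence $\varphi$ is the permutation induced by $\sigma$.
\qed

\medskip
\noindent{\em Proof of Theorem \ref{four}.}
Necessity was observed in Section \ref{prelim}. Conversely, let $\varphi$ respect $\R_4$, $\E$ and rigidity. Then Lemma \ref{rigidtransfer} holds by assumption. Lemma \ref{solitarytransfer} holds as well, because by (F2) a field $U$ is solitary in a rigid field $M\supset U$ exactly when $\E(t(M),t(U))$ holds. The rest of the proof used only $\R_4$.
\qed

\section{An example and a question}

We first record what the two relations imply about the usual invariants.

\begin{cor}
A permutation of $\T$ which respects $\R_5$ and $\R_6$ preserves Chern numbers, Betti numbers and algebraic fundamental groups. If it also preserves topological fundamental groups, it is the identity or complex conjugation.
\end{cor}

\begin{proof}
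The first three invariants are unchanged by Galois conjugation. The last assertion follows from Theorem \ref{main} and the result of \cite{g-j} quoted in the introduction.
\end{proof}

Theorem \ref{main} does not extend from permutations to arbitrary maps $\T\to\T$ which carry diagrams to diagrams.

\begin{ex}
{\rm For $K\in\cP$ with minimal model $S$, let $\tilde K\subset F$ be the function field of the \'etale covering of $S$ with group $H_1(S,\Z/2)$. The type of $\tilde K$ depends only on the type of $K$, and $K\subset L$ implies $\tilde K\subset\tilde L$. So the map $t(K)\mapsto t(\tilde K)$ sends tuples satisfying $\R_5$ or $\R_6$ to tuples satisfying the same relation. It does not come from the Galois group, since it multiplies $c_1^2$ by the order of $H_1(S,\Z/2)$.}
\end{ex}

\begin{oss}
{\rm For a permutation which preserves $c_1^2$, one implication in the definition of respecting a relation is enough. There are finitely many types with given $c_1^2$, so every tuple has a finite orbit, and the other implication follows by iteration.}
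\end{oss}

The relations $\R_5$ and $\R_6$ entered the proof only through Lemmas \ref{rigidtransfer} and \ref{solitarytransfer}. We do not know whether these lemmas hold under a weaker hypothesis.

\begin{question}
Does every permutation of $\T$ which respects $\R_4$ come from $\Gal(\bar\Q/\Q)$? Is the same true for the binary relation $\E$?
\end{question}

\end{document}
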